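# Temperature chaos as a consequence of the absence of ferromagnetism in the Edwards–Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nishimori, Ohzeki and Okuyama argued that a reentrant ferromagnetic boundary forces the overlap of spin glass states to vanish for some pair of temperatures. We prove a theorem that covers all pairs. Consider the Edwards–Anderson model on the hypercubic lattice of dimension $d\ge2$, with Gaussian couplings of arbitrary mean. If the averaged spin correlation at one temperature decays at a stretched-exponential rate, stably under sparse defects, then the overlap with every other temperature vanishes. Neither reentrance nor a spin glass phase is assumed. We verify the hypothesis on an explicit interval of ferromagnetic bias, where temperature chaos is therefore unconditional. The same holds for biased $\pm J$ couplings with a vanishing fraction of Gaussian bonds. We also solve a $\pm J$ model that is reentrant but has no chaos in its spin glass phase, so gauge symmetry alone cannot give the original implication.

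## I. Introduction

Rigorous theory has answered many questions about mean-field spin glasses, but few about the finite-dimensional Edwards–Anderson model [1]. Two of the open questions concern the effect of changing the temperature at fixed couplings. Scaling arguments predict temperature chaos, which means that states at different temperatures have zero overlap [2]. Simulations indicate reentrance, which means that cooling can destroy ferromagnetic order [3].

Nishimori, Ohzeki and Okuyama (NOO) proposed a link between the two [4]. They used gauge symmetry to argue that, on any lattice with a spin glass phase, reentrance implies chaos. Nishimori later specified that the conclusion is a vanishing overlap for *at least one* pair of temperatures in that phase [5]. The implication has been applied to infinite-range $p$-spin and Potts models [5,6].

On the rigorous side, Pei proved reentrance for $p$-spin models and for a decorated planar lattice whose cold phase is paramagnetic [7]. Temperature chaos is a theorem for several mean-field models, including the Sherrington–Kirkpatrick model [8]. In finite dimensions, Chatterjee [9] and Chen, Kim and Sen [10] proved chaos under perturbations of symmetrically distributed couplings. We have found no published proof of temperature chaos on the hypercubic lattice.

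Here we show that the absence of ferromagnetism, in a quantitative form, implies temperature chaos on that lattice. The conclusion holds for every second temperature and with a power-law rate. The hypothesis concerns a single point of the phase diagram, which may lie on either side of the multicritical bias. We prove the hypothesis for all biases below an explicit threshold. We also give a counterexample to the NOO proposition in the generality in which it was stated.

The proof draws on several earlier ideas. That a change of temperature acts like noise on renormalized couplings is the classical heuristic for chaos [2,11]. We spread this effect through the lattice with a mobile defect, as in path arguments for kinetically constrained models [12]. Our operator estimate resembles the detectability lemma [13], and the final orthogonal expansion is in the spirit of Refs. [9,10].

Section II defines the model and the hypothesis. Section III proceeds from one bond to one block and then to the whole lattice, and ends with applications and the counterexample. Section IV summarizes what is proved and what remains open.

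## II. Formulation of the problem

### A. Problem definition

We place Ising spins on the torus $(\mathbb Z/L\mathbb Z)^d$, $d\ge2$, which has $N=L^d$ sites. The Boltzmann weight is $\exp(\beta\sum_{\langle uv\rangle}J_{uv}S_uS_v)$ with $0<\beta<\infty$. The couplings are independent, with a law $\mu$ that satisfies

$$
\mu(dJ)\ge\rho\,e^{-J^2}dJ,\qquad \int e^{J^2/4}\mu(dJ)\le C_0 \tag{1}
$$

for some $\rho>0$. The main example is the Gaussian law of mean $\gamma\ge0$ and variance one, whose Nishimori line (NL) is $\beta=\gamma$ [14]. We allow $\mu$ to depend on $L$, provided that $C_0$ is fixed and $\rho=L^{-o(1)}$.

Thermal and disorder averages are written $\langle\cdots\rangle$ and $[\cdots]$. Two replicas at inverse temperatures $\beta_1,\beta_2$ have the overlap $R=N^{-1}\sum_uS_u^{(1)}S_u^{(2)}$, and

$$
[\langle R^2\rangle]=N^{-2}\sum_{a,b}[f_1f_2],\qquad f_i=\langle S_aS_b\rangle_{\beta_i}. \tag{2}
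$$

If $[\langle R^2\rangle]\to0$, the overlap distribution converges to a delta function at zero. This is temperature chaos as defined in Ref. [4].

### B. Strictly non-ferromagnetic points

Call a set $D$ of bonds *$\epsilon$-sparse* if every connected set of $k\ge\sqrt L$ bonds contains at most $\epsilon k$ bonds of $D$. Let $\mu_M$ be $\mu$ conditioned on $|J|\le M$. Let $[\cdots]_{D,M}$ be the average in which the couplings on $D$ are frozen and the others are drawn from $\mu_M$.

**Definition.** The point $(\beta,\mu)$ is *strictly non-ferromagnetic* if there are $\epsilon,\alpha>0$ such that, for all large $L$,

$$
\big|[\langle S_aS_b\rangle_\beta]_{D,M}\big|\le e^{-L^\alpha}\qquad\text{whenever }|a-b|\ge\sqrt L. \tag{3}
$$

This is required for every $\epsilon$-sparse $D$, all frozen values, and every $M\in[1/\epsilon,\infty]$.

Condition (3) says that ferromagnetic correlations decay, and that they still decay after rare defects are inserted and the tail of $\mu$ is cut off. It involves only the first moment of the correlation, so it allows spin glass order.

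## III. Relation between ferromagnetism and temperature chaos

In Secs. III A–III E we fix $\beta_1\ne\beta_2$, two sites $a,b$ and a small $\eta>0$. We write $\beta_-<\beta_+$ for the two inverse temperatures and set

$$
\ell=\lceil L^\eta\rceil,\quad n=\lceil\ln^2L\rceil,\quad M=\sqrt{8d^2\eta\ln L},\quad X=(16d^2+1)M .
$$

A quantity is *negligible* if it is $O(L^{-K})$ for every $K$, and $\simeq$ denotes equality up to a negligible term. A quantity is *moderate* if it is at most $L^{C\eta}$ for large $L$, where $C$ depends on $d$ alone. Other constants $c,C$ may depend on $d,\beta_i,C_0,\epsilon$. All estimates are uniform in sites, blocks and frozen couplings.

### A. Dependence on one bond

Conditioning on the product of the two spins of a bond shows that, as a function of its coupling $x$,

$$
f_i(x)=A+B\tanh(\beta_ix+h),\qquad |A|+|B|\le1. \tag{4}
$$

Here $h$ is the cavity field on the bond. We allow $x=+\infty$, which forces the two spins to be equal. We need linear formulas for $f_i$ at one value of $x$ that work at both temperatures.

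*Finite values.* By Eq. (4), $f_i$ is analytic and bounded by 1 in the strip $|\operatorname{Im}x|\le\pi/(4\beta_+)$. So is a product of two such functions. By Bernstein's theorem [15], any such function $\phi$ is within $Ce^{-cn}$ of a polynomial of degree $n$ on each real interval of length 2.

Let $p_j$ be the orthonormal Legendre polynomials on $[-1,1]$, and put $g(s)=\sum_{j\le n}p_j(0)p_j(s)$ on that interval. Then $|g|\le(n+1)^2$, and integration against $g$ evaluates polynomials of degree at most $n$ at zero. Hence

$$
\phi(x)\simeq\int_{-1}^1 g(s)\,\phi(x+s)\,ds\qquad(x\in\mathbb R). \tag{5}
$$

This lets us introduce absent bonds at negligible cost. Define

$$
\nu=\mu+w\,\big(\delta_0-g(J)\,dJ\big),\qquad w=\frac{\rho}{2e(n+1)^2}. \tag{6}
$$

This is a probability measure that agrees with $\mu$ outside $[-1,1]$, and $\nu\ge w\delta_0+\frac\rho2e^{-J^2}dJ$. By Eq. (5), $\mu$ and $\nu$ give the same average to $\phi$ up to a negligible error. The same is true of $\mu_M$ and $\nu_M$.

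*Infinite value.* Put $n'=\lceil(\ln L)^{3/4}\rceil$. Take $n'+1$ equally spaced points $z_j=e^{-2\beta_is_j}$ spanning $[e^{-2\beta_i},1]$. Let $\lambda_i$ give $s_j$ the Lagrange weight $\prod_{l\ne j}z_l/(z_l-z_j)$, which extrapolates to $z=0$.

The signed measure $\lambda_i$ has total mass 1 and annihilates $e^{-2j\beta_is}$ for $1\le j\le n'$. If $\Delta$ is the spacing of the $z_j$, its total variation is at most $(2/\Delta)^{n'}/n'!\le C^{n'}$. The convolution $\lambda=\lambda_1*\lambda_2$ is supported in $[0,2]$, has mass 1 and variation $L^{o(1)}$, and annihilates both families of exponentials.

Insert $1-\tanh y=2\sum_{j\ge1}(-1)^{j-1}e^{-2jy}$ in Eq. (4). For $y\ge\beta_iM$, the remainder after $n'$ terms is at most $2e^{-2\beta_iMn'}$, which is negligible. Thus, for both $i$,

$$
f_i(+\infty)\simeq\int f_i(X+s)\,\lambda(ds)\qquad\text{if }|h|\le\beta_i(X-M). \tag{7}
$$

### B. Parallel and series moves

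Two elementary changes of the couplings preserve $\langle S_aS_b\rangle_\beta$.

*Parallel move.* Let $y,u,z,v$ be the corners of a plaquette in cyclic order, with $J_{yu}=J_{yv}=\infty$. Then $S_u=S_v$, so $(J_{uz},J_{vz})$ can be replaced by $(0,J_{uz}+J_{vz})$. This move is valid at every temperature.

*Series move.* Suppose that a site $u\ne a,b$ has at most two nonzero couplings. Summing over $S_u$ shows that the pair $(s,\pm s)$ is equivalent to $(\infty,\pm\psi_\beta(s))$, where

$$
\psi_\beta(s)=\frac{1}{2\beta}\ln\cosh2\beta s\qquad(s\ge0).
$$

This move depends on the temperature.

A series move at $\beta_+$ followed by the reverse move at $\beta_-$ turns $(\infty,\pm x)$ into $(\infty,\pm\Psi(x))$, where $\Psi=\psi_{\beta_-}\circ\psi_{\beta_+}^{-1}$. Strict convexity of $\ln\cosh$ gives $\Psi(x)<x$ for $x>0$. Moreover, $\Psi(x)/x\to\beta_-/\beta_+$ as $x\to0$, and $x-\Psi(x)\to\frac{\ln2}{2}(\beta_-^{-1}-\beta_+^{-1})$ as $x\to\infty$. Therefore

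$$
0\le\Psi(x)\le x-c\min(x,1). \tag{8}
$$

Alternating the two temperatures thus drives a coupling to zero.

### C. One block

A *block* is a box of sites, with sides between $\ell$ and $2\ell$, that contains neither $a$ nor $b$. Its bonds are those with both ends in the box. Its *core* consists of the sites at distance at least 4 from the complement. Its *interior bonds* are those touching the core.

We work in the $L^2$ space of the couplings of the block, with the product measure formed from $\nu$. Let $\mathcal G_i$ be the set of functions obtained from $f_i$ by freezing the outside couplings at arbitrary real values. A configuration is *good* if all couplings of the block satisfy $|J|\le M$. Let $G$ denote multiplication by the indicator of this event.

Call an operator *reducible* if it can be written as $A_1+A_2$, where each $A_i$ has moderate norm and $\|A_i\phi\|$ is negligible uniformly in $\phi\in\mathcal G_i$. This property survives sums with a moderate number of terms and left multiplication by operators of moderate norm.

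Consider a measurable map $\xi$ that changes good configurations on a fixed set $W$ of at most $6d$ bonds. Call $\xi$ *tame* if $W$ contains a fixed tree with at most $4d$ sites, none on the boundary of the block, such that:

- each new coupling on the tree is identically $+\infty$ or lies in $[-2X,2X]$;
- all other couplings of the block lie in $[-2M,2M]$.

**Observation 1.** *For a tame $\xi$ there is an operator $A_\xi$ of moderate norm such that $A_\xi\phi\simeq G\,(\phi\circ\xi)$ pointwise for all $\phi\in\mathcal G_1\cup\mathcal G_2$.*

To define $A_\xi F$, start from $G\,(F\circ\xi)$. Replace each infinite coupling by the integral in Eq. (7). Then replace the value on each bond of $W$ by the integral in Eq. (5).

We must check the condition on $h$ in Eq. (7). Removing a bond splits the tree into two components. Flipping all spins of one component reverses that bond and preserves the other bonds of the tree. It affects at most $8d^2$ further bonds, each of strength at most $2M$. Hence $|h|\le16d^2\beta_iM=\beta_i(X-M)$, whatever the other couplings on the tree are. The replacements can therefore be made one at a time, and each multiplies the earlier errors by only $L^{o(1)}$.

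For the norm, the lower bound on $\nu$ gives

$$
|A_\xi F|\le L^{o(1)}\int_{[-3X,3X]^W}|F|\,dx\le L^{o(1)}\big(2e^{9X^2}/\rho\big)^{6d}\int|F|\,d\nu^{W}.
$$

The prefactor is moderate. ∎

Write $\xi\sim\xi'$ if $A_\xi-A_{\xi'}$ is reducible. This holds whenever $\phi\circ\xi\simeq\phi\circ\xi'$ for all $\phi$ in *one* of the two classes $\mathcal G_i$. In particular, the choice of $W$ does not matter, and every parallel or series move between tame maps gives this relation. The relation is transitive along chains of moderate length.

For a core site $y$, let $\xi_y$ set the $2d$ couplings at $y$ to $+\infty$. Let $A_y$ be the corresponding operator, with $W$ equal to these $2d$ bonds. We show that this star of infinite bonds can be moved.

**Observation 2.** *If $y$ and $u$ are adjacent core sites, then $\xi_y\sim\xi_u$.*

Let $\xi_{yu}$ make all bonds at $y$ and at $u$ infinite. Let $\zeta$ make the bonds at $y$ infinite and the remaining bonds at $u$ zero. We show that $\xi_y\sim\zeta$ and $\xi_{yu}\sim\zeta$. Exchanging $y$ and $u$ then gives $\xi_y\sim\xi_{yu}\sim\xi_u$.

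Start from $\xi_y$ or $\xi_{yu}$. We set the bonds $uz$, $z\ne y$, to zero one at a time, beginning with the bond collinear with $yu$. Each is removed in three steps.

1. Every other surviving bond $uz'$, $z'\ne y$, is perpendicular to $yu$. It lies on a plaquette $y,u,z',v$ with $J_{yu}=J_{yv}=\infty$. Transfer it to $vz'$ by a parallel move. The site $u$ now has only the couplings $(J_{yu},J_{uz})=(\infty,x)$.

2. Suppose first that $|x|\le X+2$. By Eq. (8), $Cn$ pairs of series moves reduce $|x|$ below $e^{-n}$. We may then replace $x$ by zero, since $|\partial f_i/\partial x|\le\beta_i$.

   Otherwise $x=\infty$. Write $\xi(x)$ for the current map. By Eq. (7), the operator $A_{\xi(\infty)}-\int A_{\xi(X+s)}\lambda(ds)$ is reducible. We have just shown that $\xi(X+s)\sim\xi(0)$. Since $\lambda$ has mass 1 and moderate variation, $\xi(\infty)\sim\xi(0)$.

3. Undo the parallel moves.

All these maps are tame. The set $W$ consists of the bonds at $y$ and $u$ and the $2d-2$ bonds $vz'$. The tree consists of the bonds at $y$, the current bond $uz$, and the other infinite bonds. It has no cycle, because each $z'$ is attached by at most one of $uz'$ and $vz'$. The series moves use values $s\le|x|+C\le2X$, and finite transferred couplings are at most $2M$ in absolute value. ∎

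Let $P_uF$ be $G$ times the $\nu_M$-average of $F$ over the couplings at $u$. These are commuting orthogonal projections. The projection

$$
\Pi=G-\prod_{u\in\text{core}}P_u
$$

extracts the dependence on the interior couplings within good configurations.

**Observation 3.** *The projection $\Pi$ is reducible.*

Call a core site $y$ *empty* if all $4d^2$ bonds touching its neighbors have zero coupling. Then $y$ and its neighbors are isolated spins, so $\phi\circ\xi_y=\phi$ for both classes. The core contains $c\ell^d$ sites with disjoint such sets of bonds. Each is empty with probability at least $w^{4d^2}=L^{-o(1)}$. The probability that no site is empty is therefore negligible.

Order the core. Let $\chi_y$ indicate that $y$ is the first empty site, and let $\chi_\emptyset$ indicate that there is none. For any core site $u$,

$$
G-A_u=\sum_y\chi_y(G-A_y)+\sum_y\chi_y(A_y-A_u)+\chi_\emptyset(G-A_u).
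$$

The first sum and the last term send both classes to functions of negligible norm. The second sum is reducible by Observation 2, applied along paths in the core. Thus $G-A_u$ is reducible.

On good configurations, $A_uF$ does not depend on the couplings at $u$. Hence $G-P_u=(G-P_u)(G-A_u)$ is reducible. Finally, $\Pi=\sum_u\big(\prod_{u'<u}P_{u'}\big)(G-P_u)$. ∎

### D. Many blocks

Tile the torus by boxes with sides between $\ell$ and $2\ell$. The boxes not containing $a$ or $b$ are blocks. Given $J$, select each good block independently with probability $\kappa$ and redraw its interior couplings from $\mu_M$. Call the result $J'$.

**Observation 4.** *For any law obeying Eq. (1), there is a $\kappa$ with $1/\kappa$ moderate such that*

$$
\big|[f_1f_2]\big|\le[f_1(J)f_1(J')]^{1/2}+\text{negligible}. \tag{9}
$$

We first work with $\nu$. In each block write $\Pi=A_1+A_2$ as in Observation 3, with $\|A_i\|\le\Lambda$ for a common moderate $\Lambda\ge1$. Put

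$$
Q_i=A_i^*A_i/\Lambda^2,\qquad U=(1-Q_2)(1-Q_1).
$$

For any $F$, let $F'=(1-Q_1)F$. Since $0\le Q_i\le1$,

$$
\|F\|^2-\|UF\|^2\ge(F,Q_1F)+(F',Q_2F').
$$

The triangle inequality gives $(F,Q_2F)\le2(F',Q_2F')+2(F,Q_1F)$. Consequently,

$$
\|\Pi F\|^2\le2\Lambda^2\,\big(F,(Q_1+Q_2)F\big)\le6\Lambda^2\big(\|F\|^2-\|UF\|^2\big).
$$

In other words, $U^*U\le1-\kappa\Pi$ with $\kappa=1/(6\Lambda^2)$.

Different blocks $B$ act on disjoint sets of variables, and $\|Q_{i,B}f_i\|$ is negligible. Telescoping gives $f_i\simeq\prod_B(1-Q_{i,B})f_i$ in norm, and so $(f_2,f_1)\simeq(f_2,\prod_BU_Bf_1)$. Tensor products preserve inequalities between positive operators. Therefore

$$
\Big\|\prod_BU_Bf_1\Big\|^2\le\Big(f_1,\prod_B(1-\kappa\Pi_B)f_1\Big).
$$

The right-hand side is $[f_1(J)f_1(J')]$ for the law $\nu$. Since $|f_2|\le1$, this proves Eq. (9) for $\nu$.

To return to $\mu$, condition on the couplings with $|J|>M$ and on the selected blocks. These data have the same distribution under $\mu$ and $\nu$. The remaining variables are independent, and each enters one or both factors of the products in Eq. (9). By Eq. (5), their laws can be changed from $\nu_M$ to $\mu_M$ one at a time, with negligible total error. ∎

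### E. Temperature chaos outside the ferromagnetic phase

We now assume that $(\beta_1,\mu)$ is strictly non-ferromagnetic and that $|a-b|\ge\sqrt L$. We may take $\alpha\le1/2$. Put $n_0=L^{\alpha/2}$, and choose $\eta\le1/(8d)$ so small that $\kappa n_0/\ell^d\ge L^{\alpha/4}$ for large $L$.

*Large couplings are sparse.* Let $O$ be the set of bonds with $|J|>M$. By Eq. (1), each bond belongs to $O$ with probability at most $\epsilon_0=C_0L^{-2d^2\eta}$. Let $D$ be the set of bonds within distance $r=2d\ell+2$ of $O\cup\{a,b\}$. We claim that, except with negligible probability, $D\cup\Gamma'$ is $\epsilon$-sparse for every set $\Gamma'$ of at most $n_0$ bonds.

The set $\Gamma'$ and the neighborhoods of $a$ and $b$ contain fewer than $\epsilon\sqrt L/2$ bonds. A violating connected set of $k$ bonds must therefore pass within distance $r$ of $j=\lceil\epsilon k/(Cr^d)\rceil$ distinct bonds of $O$. List these bonds along a closed walk of length $2k$ through the connected set. Their successive distances sum to at most $2k+Cjr\le Cjr^d$.

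There are at most $dN(Cr^d)^{dj}$ such lists. The probability of a violation is thus at most

$$
dN\,(Cr^{d^2}\epsilon_0)^j\le dN\,2^{-j}.
$$

Since $j\ge cL^{3/8}$, the sum over $\sqrt L\le k\le dN$ is negligible.

*Orthogonal expansion.* Condition on such an $O$ and on its couplings. The other couplings are independent with law $\mu_M$. Write $f_1=\sum_\Gamma f_\Gamma$ for the Efron–Stein decomposition [16]. The term $f_\Gamma$ depends only on the couplings in $\Gamma$ and has mean zero in each of them. The terms are orthogonal, and $\sum_\Gamma\|f_\Gamma\|^2\le1$. Conditionally,

$$
[f_1(J)f_1(J')]=\sum_\Gamma\|f_\Gamma\|^2(1-\kappa)^{n(\Gamma)}, \tag{10}
$$

where $n(\Gamma)$ counts the good blocks with an interior bond in $\Gamma$.

*Small sets.* If $|\Gamma'|\le n_0$, condition (3) gives

$$
\sum_{\Gamma\subset D\cup\Gamma'}\|f_\Gamma\|^2=\big\|[f_1]_{D\cup\Gamma',M}\big\|^2\le e^{-2L^\alpha}.
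$$

There are at most $(dN+1)^{n_0}$ sets $\Gamma'$. Hence the terms of Eq. (10) with $|\Gamma\setminus D|\le n_0$ have negligible total weight.

*Large sets.* Equation (9) holds for every translate of the tiling, so we may average over translations. A given bond fails to be interior to a box with probability at most $C/\ell$. By Markov's inequality, at least half of $\Gamma\setminus D$ is interior, except with probability $2C/\ell$.

A box containing a bond outside $D$ is a good block, and it has at most $d(2\ell)^d$ bonds. If $|\Gamma\setminus D|>n_0$, the average of $(1-\kappa)^{n(\Gamma)}$ is therefore at most

$$
2C/\ell+\exp(-c\kappa n_0/\ell^d)=O(1/\ell).
$$

Equation (9) now gives $|[f_1f_2]|\le CL^{-\eta/2}$. Pairs with $|a-b|<\sqrt L$ make up a fraction $O(L^{-d/2})$ of the sum in Eq. (2). This proves our main result.

**Proposition 1.** *Let $d\ge2$ and let $\mu$ satisfy Eq. (1). If $(\beta_1,\mu)$ is strictly non-ferromagnetic, then for every $\beta_2\in(0,\infty)$ different from $\beta_1$,*

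$$
[\langle R^2\rangle]\le CL^{-c},
$$

*where $c>0$ depends only on $d$ and $\alpha$.*

**Contrapositive of Proposition 1.** *If the overlap between two distinct temperatures does not vanish, neither temperature is strictly non-ferromagnetic.*

**Remark 1.** Nothing is assumed about $\beta_2$. In a reentrant region where condition (3) holds, a cold state is orthogonal to the states at all other temperatures at the same bias, including the other cold states. Condition (3) is stronger than vanishing magnetization, and we do not prove it in that region.

**Remark 2.** The proposition does not assert that a spin glass phase exists. It shows that spin glass order, wherever it occurs under condition (3), is chaotic.

### F. An unconditional range of bias

Let $s$ be a uniform random sign independent of $J\sim\mu$, and define

$$
p(\mu)=\mathbb E\big[\mathbb E(s\mid sJ)^2\big].
$$

For Gaussian couplings, $p(\mu)=[\tanh^2\gamma J]$. Let $p_c(d)$ be the bond percolation threshold of $\mathbb Z^d$.

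**Proposition 2.** *Every temperature is strictly non-ferromagnetic, and temperature chaos holds for every pair $\beta_1\ne\beta_2$, in each of the following cases.*

*(i) The law satisfies Eq. (1) and $\limsup_Lp(\mu)<p_c(d)$.*

*(ii) The law is Gaussian with mean $\gamma\in[0,\gamma_0]$, and the NL point at bias $\gamma_0>0$ is strictly non-ferromagnetic.*

Both cases rest on Nishimori's inequality [14] in the presence of defects. Draw independent uniform signs $\sigma_u$ and put $Y_{uv}=J_{uv}\sigma_u\sigma_v$. Gauge covariance gives $\langle S_aS_b\rangle_\beta(J)=\sigma_a\sigma_b\langle S_aS_b\rangle_\beta(Y)$. By the Cauchy–Schwarz inequality,

$$
[\langle S_aS_b\rangle_\beta]_{D,M}^2\le\mathbb E\big[\mathbb E(\sigma_a\sigma_b\mid Y)^2\big]. \tag{11}
$$

For (i), we use the theorem of Abbe and Boix [17]. For independent symmetric observations of the products $\sigma_u\sigma_v$, it bounds the right-hand side of Eq. (11) by the probability that $a$ and $b$ are connected in bond percolation. The bond $uv$ is open with probability $\mathbb E[\mathbb E(\sigma_u\sigma_v\mid Y_{uv})^2]$.

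Outside $D$ this probability is $p(\mu_M)\le p(\mu)/\mu([-M,M])$. For small $\epsilon$ it is at most some fixed $p'\in(0,p_c)$. We may raise it to $p'$ and declare all bonds of $D$ open.

Explore the cluster of $a$ one bond at a time. To reach $b$, the exploration must examine at least $k=\lceil\sqrt L\rceil$ bonds. The first $k$ examined bonds form a connected set, so at most $\epsilon k$ of them lie in $D$. Each such history is at most $(p')^{-\epsilon k}$ times as likely as in homogeneous percolation on $\mathbb Z^d$. There the cluster size has an exponential tail for $p'<p_c$ [18]. The connection probability is thus at most $Ce^{-ck}(p')^{-\epsilon k}$. For small $\epsilon$ this gives condition (3) with any $\alpha<1/2$.

For (ii), let $Y^*$ consist of the exact products $\sigma_u\sigma_v$ on $D$ and untruncated observations with mean $\gamma_0$ elsewhere. We can generate $Y$ from $Y^*$ with independent randomness. On $D$ this is immediate. Elsewhere, adding Gaussian noise and rescaling lowers the mean to $\gamma$. Truncation makes $|Y_{uv}|$ stochastically smaller, and the sign of $Y_{uv}$ is correct with probability $(1+\tanh\gamma|Y_{uv}|)/2$. It can therefore be simulated by a monotone coupling followed by a random sign flip.

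Replacing $Y$ by $Y^*$ thus increases the right-hand side of Eq. (11). The posterior given $Y^*$ is the Gibbs measure at $\beta=\gamma_0$ with infinite couplings on $D$. The resulting bound is $[\langle S_aS_b\rangle_{\gamma_0}]_{D,\infty}$, with the frozen couplings sent to $+\infty$. This obeys condition (3) by assumption, and taking the square root only requires a smaller $\alpha$. ∎

Case (ii) is expected to cover all biases below the multicritical point. A proof would require a sharpness theorem for the transition on the NL, which we do not provide.

### G. The model with correlated disorder

The Gaussian version of the model of Ref. [4] has the disorder distribution

$$
P(J)\propto\frac{Z_J(\gamma)}{Z_J(\beta_p)}\prod_{\langle uv\rangle}e^{\beta_pJ_{uv}-J_{uv}^2/2},
$$

where $Z_J$ is the partition function. NOO showed that its magnetization at inverse temperature $\beta$ is distributed as the Edwards–Anderson overlap between $\beta$ and $\beta_p$ at bias $\gamma$.

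By Proposition 1, this magnetization vanishes for $\beta\ne\beta_p$ as soon as one of the two temperatures is strictly non-ferromagnetic. Throughout the range of Proposition 2, ferromagnetism can therefore occur only on the plane $\beta=\beta_p$. In Ref. [4] this conclusion depended on assuming chaos.

The identity also supplies a converse. At $\beta_p=\gamma$ it equates the magnetization of the Edwards–Anderson model with the overlap between $\beta$ and the Nishimori temperature. The conclusion of Proposition 1 thus fails at every ferromagnetic point off the NL.

### H. Reentrance without temperature chaos

The proof of Proposition 1 used the local structure of the lattice and of the coupling law. The proposition of Ref. [4] was instead stated for arbitrary lattices, including those of unbounded degree. We show that it fails in that generality, even in the one-pair form of Ref. [5]. Like Ref. [7], we use competing series–parallel branches.

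An *$(m,l)$-bundle* consists of $m$ parallel paths of length $l$. Take a root $o$ and $k$ hubs. Attach $100^k$ leaves to each hub, and join each hub to $o$ by two parallel branches:

- branch A is a chain of $4^k$ bundles of type $(4^k,k)$;
- branch B is one bundle of type $(5^k,2k)$.

The couplings are independent, equal to $\pm1$, and have mean $\theta\in[0,1)$. Put $t=\tanh\beta$, so that the NL is $t=\theta$. We let $k\to\infty$. All estimates below hold in probability.

An $(m,l)$-bundle acts as a coupling $\operatorname{artanh}(t^l)\,\Sigma$, where $\Sigma$ is a sum of $m$ independent signs of mean $\theta^l$.

*Branch A.* If $\theta\le1/2$, a bundle has $\Sigma=0$ with probability

$$
\binom m{m/2}2^{-m}(1-\theta^{2k})^{m/2}\ge c\,2^{-k},\qquad m=4^k.
$$

Some bundle in the chain then vanishes with probability tending to one, and the effective coupling $K_A$ is zero.

If $\theta>1/2$, Hoeffding's inequality shows that every bundle has $\Sigma$ within a factor 2 of its mean, except with probability $2\cdot4^ke^{-(4\theta^2)^k/8}$. The bundle couplings $K_j$ are then of order $(4\theta t)^k$. From $\tanh K_A=\prod_j\tanh K_j$ we obtain

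$$
\min_jK_j-\tfrac12\ln(2\cdot4^k)\le K_A\le\min_jK_j .
$$

Hence $K_A$ is of order $(4\theta t)^k$ if $4\theta t>1$, and it tends to zero if $4\theta t<1$.

*Branch B.* For $\theta<5^{-1/4}$, the central limit theorem gives $K_B=(1+o(1))(\sqrt5\,t^2)^kZ$. Here $Z=5^{-k/2}\Sigma$ is asymptotically standard normal and does not depend on the temperature.

*Phase diagram.* Given the root, the hubs $x$ are independent and $\langle S_oS_x\rangle=\tanh(K_A+K_B)$. Almost all sites are leaves. By the law of large numbers, the magnetization and overlap are asymptotically

$$
\frac{\theta t}{k}\sum_xS_x\qquad\text{and}\qquad\frac{t_1t_2}{k}\sum_xS_x^{(1)}S_x^{(2)}.
$$

For $\theta<5^{-1/4}$, away from phase boundaries, there are three cases.

| Phase | Region | Limit of $\langle S_oS_x\rangle$ | Magnetization |
|---|---|---|---|
| Ferromagnet | $\theta>\frac12$ and $4\theta t>\max(1,\sqrt5t^2)$ | $1$ | $\pm\theta t$ |
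| Spin glass | $t>5^{-1/4}$ and $\theta<\max(\frac12,\frac{\sqrt5}{4}t)$ | $\operatorname{sgn}Z$ | $0$ |
| Paramagnet | otherwise | $0$ | $0$ |

For $\theta\ge5^{-1/4}$ there is no spin glass phase. Indeed, $K_B$ has positive mean, and its fluctuation is $O((\sqrt5t^2)^k)$. This either tends to zero or is dominated by $K_A$, since $4\theta t>\sqrt5t^2$.

For $1/2<\theta<\sqrt5/4$, the system is ferromagnetic on the NL and becomes a spin glass on cooling past $t=4\theta/\sqrt5<1$. In the spin glass phase each hub has the orientation $\operatorname{sgn}Z$ relative to the root at all temperatures. We have therefore proved the following.

**Proposition 3.** *On these graphs the $\pm J$ model has a spin glass phase at finite temperature and a reentrant boundary between the ferromagnetic and spin glass phases. For any two temperatures in the spin glass phase at the same bias, the overlap distribution converges to $\frac12\delta_{t_1t_2}+\frac12\delta_{-t_1t_2}$. No such pair is chaotic.*

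**Remark.** The gauge identities of Ref. [4] hold in this example. At a reentrant bias they compare a spin glass temperature with the Nishimori temperature, which is ferromagnetic there. The vanishing overlap they produce is between two different phases, and it does not constrain pairs within the spin glass phase.

### I. Generalization

Equation (1) requires only a small Gaussian component. Take $\pm J$ couplings of mean $\theta$, and replace each by a standard Gaussian variable with probability $1/\ln L$. Then Eq. (1) holds with $\rho=L^{-o(1)}$, and $p(\mu)\le\theta^2$. Proposition 2 gives chaos for all pairs of temperatures whenever $\theta^2<p_c(d)$.

In three dimensions, the numerical value $p_c\approx0.2488$ [19] shows that this covers fractions of positive bonds from $1/2$ to about $0.749$. The multicritical point is estimated at $0.7682$ [20].

Diluted Gaussian couplings, and $\pm J$ couplings smeared by Gaussian noise, also obey Eq. (1) after rescaling. The pure $\pm J$ law does not, because Eqs. (5)–(7) need a continuum of coupling values.

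## IV. Conclusion

Reference [4] raised the question of how the ferromagnetic boundary is related to temperature chaos. On the hypercubic lattice, for couplings with a Gaussian component, we have shown that every strictly non-ferromagnetic state has zero overlap with the states at all other temperatures. This gives unconditional chaos on an explicit range of bias. It also gives chaos in any reentrant region where ferromagnetic correlations decay as in condition (3). On general graphs, reentrance need not produce even one chaotic pair in the spin glass phase.

Three problems remain open here. The first is to derive condition (3) from vanishing magnetization in the interior of the non-ferromagnetic phase. The second is to remove the vanishing Gaussian fraction from the $\pm J$ model. The third is to include zero temperature.
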